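\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\di}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\f}{\mathfrak f}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}

\begin{document}

\title[Families of minimal Lagrangian surfaces]{Continuous families of compact minimal Lagrangian surfaces of higher genus in $\C P^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the loop group method to show that compact minimal Lagrangian surfaces of higher genus in $\C P^2$ need not be rigid. For every odd $g\ge3$ we construct families, of arbitrarily large dimension, of pairwise non-congruent minimal Lagrangian immersions of genus $g$. For odd $g\ge5$ we obtain such families of special Lagrangian cones in $\C^3$ with immersed links of genus $g$.
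\end{abstract}

\maketitle

\section{Introduction}

An oriented minimal Lagrangian surface in $\C P^2$ lifts, on a cover of degree at most three, to the link of a special Lagrangian cone in $\C^3$. Such cones describe singularities of special Lagrangian $3$-folds, and their deformations enter into the deformation theory of these singularities (\cite{Joyce}).

In a conformal coordinate $w$ the surface is determined by its metric $2e^u|dw|^2$ and a cubic differential $\psi\,dw^3$, subject to
\begin{equation}\label{GC}
u_{w\bar w}+e^u-|\psi|^2e^{-2u}=0,\qquad \psi_{\bar w}=0 .
\end{equation}

In genus zero there is only the totally geodesic sphere (\cite{Yau}). Tori are described by spectral curves (\cite{Sh,MM,Mc}), and Carberry and McIntosh \cite{CM} proved that they come in families of every dimension. These deformations move a line bundle on the spectral curve and rely on the monodromy being abelian. In higher genus, Haskins and Kapouleas \cite{HK} obtained countably many examples of each odd genus by gluing, and Heller, Ouyang and Pedit \cite{HOP} found embedded special Legendrian surfaces conformal to Fermat curves of large degree. We know of no result in the literature which deforms a compact immersed example of genus $g\ge2$, or which shows that there are uncountably many. In round spheres large families of minimal surfaces of any genus are known (see \cite{Br,Ca}). The twistor method available there does not apply here, since a compact minimal Lagrangian surface of positive genus is never superminimal.

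Starting from the loop group formulation of Dorfmeister and Ma \cite{DM1,DM2}, we prove that the phenomenon of \cite{CM} occurs in every odd genus.

\begin{theorem}\label{main}
Let $g\ge3$ be odd and let $N\ge1$. There exist a compact Riemann surface $\Sigma$ of genus $g$ and a real analytic family of conformal minimal Lagrangian immersions
\[
f_\ell:\Sigma\to\C P^2,\qquad \ell\in(\C P^1)^N,
\]
with the following properties.
\begin{enumerate}
\item All $f_\ell$ have the same cubic differential and the same area. For each $\lambda\in S^1$ the monodromy representations of their extended frames are conjugate.
\item Different values of $\ell$ give different induced metrics on $\Sigma$. Each $f_\ell$ is congruent to only finitely many members of the family.
\item On a non-empty open subset of $(\C P^1)^N$ the $f_\ell$ are pairwise non-congruent, and none of them factors through a non-trivial covering.
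\end{enumerate}
\end{theorem}

Here congruence allows any ambient isometry and any reparametrization.

\begin{theorem}\label{cones}
For odd $g\ge5$ the same statement holds for special Legendrian immersions $\Sigma\to S^5$. Thus special Lagrangian cones in $\C^3$ with immersed links of genus $g$ come in non-trivial families of arbitrarily large dimension.
\end{theorem}

Our surfaces cover a torus with one cone point of order two. Its monodromy consists of matrices $A,B,C$ with $BAB^{-1}=AC$ and $C^2=I$. If the $(-1)$-eigenplane of $C$ is invariant for some value of $\lambda$, then $A$ and $B$ anticommute on this plane. On a fourfold cover \emph{every} line in the plane is therefore invariant, and dressing by these lines gives a $\C P^1$ of surfaces. The decisive point is that such an invariant plane is cut out by one holomorphic equation in $\lambda$, so that it persists under perturbation. We create $N$ invariant planes on a cylinder, where the monodromy is hypergeometric, and then close the cylinder up.

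Section \ref{sec:pre} fixes the notation and describes the dressing, and Section \ref{sec:mon} treats the monodromy. The solutions on the cylinder are constructed in Section \ref{sec:cyl} and shown to be non-degenerate in Section \ref{sec:nondeg}. In Section \ref{sec:tori} we pass to tori, and in Section \ref{sec:fam} we prove the two theorems.

Several ingredients have predecessors. Dressing by rational loops is developed in \cite{TU}, and for the Tzitz\'eica equation in \cite{Wang}. That dressing along invariant lines preserves the topology is used in \cite{KSS,DK}. Heller \cite{He} showed that isospectral transformations of compact minimal surfaces of higher genus in $S^3$ are generated by dressing at reducible connections; for the surfaces in \cite{HHT} there are none. Lemma \ref{alg} and the invariant form in Section \ref{sec:cyl} belong to the theory of Beukers and Heckman \cite{BH}, and the relation between $A,B,C$ is a case of the one defining the Calogero--Moser spaces of \cite{Ob}. Unitarization and asymptotics follow the pattern of \cite{SKKR,KRS}, and Section \ref{sec:tori} is an end-to-end gluing in the sense of \cite{JP}. Apart from standard elliptic theory and the background recalled in Section \ref{sec:pre}, everything we need is proved below.

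\section{Preliminaries}\label{sec:pre}

\subsection{Extended frames}
Let $E_{jk}$ be the matrix units, $H=\di(1,-1,0)$ and $S=E_{12}+E_{21}+E_{33}$. Put
\begin{equation}\label{alpha}
\begin{gathered}
\Phi=e^{u/2}(E_{13}+E_{32})+\psi e^{-u}E_{21},\\
\alpha^\lambda=\big(\lambda^{-1}\Phi+\tfrac12u_wH\big)dw-\big(\lambda\Phi^*+\tfrac12u_{\bar w}H\big)d\bar w .
\end{gathered}
\end{equation}
The connections $d+\alpha^\lambda$, $\lambda\in\C^*$, are flat if and only if \eqref{GC} holds. On a simply connected surface $\D$ with base point $p_0$, the \emph{extended frame} is the solution of $dF=F\alpha$, $F(p_0,\lambda)=I$. It lies in $SU(3)$ for $\lambda\in S^1$. The map $\f=F(\cdot,1)e_3$ is a minimal Legendrian immersion, and $f=[\f]$ is a minimal Lagrangian immersion with metric $2e^u|dw|^2$. This is \cite[Section 2.5]{DM1}, with $\lambda,\psi$ replaced by $i\lambda,-\psi$. One has
\begin{equation}\label{hopf}
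\f_{ww}\cdot\overline{\f_{\bar w}}=-\psi,\qquad \f_{\bar w\bar w}\cdot\overline{\f_w}=\bar\psi .
\end{equation}
A change of coordinate $w=w(z)$ multiplies $F$ on the right by $\di(t,t^{-1},1)$, where $t=w'/|w'|$. We denote the group of these unitary matrices by $K$. Thus the $d+\alpha^\lambda$ are connections on a Hermitian bundle which does not depend on $u$.

\subsection{The loop group method}
Let $\epsilon=e^{\pi i/3}$, $P=\epsilon^2E_{12}+\epsilon^4E_{21}+E_{33}$ and $\sigma(G)=P(G^t)^{-1}P^{-1}$. This automorphism of $GL(3,\C)$ has order six, preserves unitary and positive definite matrices, and satisfies $\overline{\sigma(G)}=\sigma^{-1}(\bar G)$. Its positive definite fixed points are the matrices $\di(r,r^{-1},1)$, $r>0$. On the Lie algebra, its eigenspaces for $\epsilon^{-1}$, $1$ and $\epsilon$ are spanned respectively by
\[
E_{13}+E_{32},\ E_{21};\qquad H;\qquad E_{23}+E_{31},\ E_{12},
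\]
and $\di(1,1,-2)$ has eigenvalue $-1$. A loop is \emph{twisted} if $G(\epsilon\lambda)=\sigma(G(\lambda))$. Both $\alpha$ and $F$ are twisted.

\begin{lemma}[cf.\ \cite{DPW}]\label{normal}
Let $\alpha$ be a twisted family of flat connection forms, skew-Hermitian on $S^1$, which extends holomorphically to the unit disk except for a simple pole at $0$ with residue
\begin{equation}\label{res}
\big(a_0(E_{13}+E_{32})+b_0E_{21}\big)dw,\qquad a_0\text{ nowhere zero}.
\end{equation}
After a gauge in $K$, which is trivial if $a_0>0$, it has the form \eqref{alpha} with $e^{u/2}=|a_0|$ and $\psi=a_0^2b_0$.
\end{lemma}

\begin{proof}
Reflection in $S^1$ gives $\alpha=\lambda^{-1}\alpha_{-1}+\alpha_0-\lambda\alpha_{-1}^*$, where $\alpha_0$ has values in $i\R H$. Gauge so that $a_0>0$. The $(1,3)$-entry of the $\lambda^{-1}$-term of the flatness equation then determines $\alpha_0$.
\end{proof}

Let $\eta$ be a twisted holomorphic potential with residue \eqref{res}. A \emph{parallel metric} for $\eta$ is a real analytic family $h(w,\lambda)$, $\lambda\in S^1$, of positive definite matrices of determinant one which has the form $h=\Psi^*h_0(\lambda)\Psi$ for local solutions of $d\Psi=\Psi\eta$. If $h$ is twisted, the Iwasawa decomposition (\cite{PS,DPW}) gives a unique, smoothly varying factorization
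\begin{equation}\label{iwa}
h=V_+^*V_+,\qquad V_+|_{\lambda=0}=\di(r,r^{-1},1),\quad r>0,
\end{equation}
where $V_+$ is twisted, and holomorphic and invertible on the unit disk. Lemma \ref{normal} applies to $V_+\eta V_+^{-1}-dV_+V_+^{-1}$. It yields a solution of \eqref{GC} with $e^{u/2}=r|a_0|$ and $\psi=a_0^2b_0$.

\subsection{Solutions with a cone point}\label{sub:cone}
From now on $w=x+iy$ is the standard coordinate of $\C$, and $\psi$ is a positive constant. Let $\Omega$ be $2\pi i\Z$ or $2\pi i\Z+2L\Z$ with $L>1$. We call $\C/\Omega$, with an orbifold point of order two at $0$, \emph{the cylinder} or \emph{the torus}. Let $\D$ be its universal orbifold cover and $\Gamma$ the deck group. Then $w:\D\to\C$ is simply branched at all points over $\Omega$. Let $\hat\Gamma$ be generated by $\Gamma$ and the lifts of the reflection $\iota(w)=-\bar w$.

A \emph{solution} on the cylinder or torus is a smooth $\Gamma$-invariant conformal metric on $\D$ which satisfies \eqref{GC} with the cubic differential $\psi\,dw^3$. We write it as $2e^u|dw|^2$, so that $u+\log|w|$ is a smooth function of $z=\sqrt w$ near the cone point. It is \emph{even} if $u\circ\iota=u$. Matrices refer to the coordinate $w$, except at the cone point, where $z$ is used.

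Choose $p_0$ over $w=1$. The monodromy is defined by $F(\gamma p,\lambda)=\rho_\lambda(\gamma)F(p,\lambda)$. Let $a\in\Gamma$ correspond to the circle $x=1$, run through with increasing $y$. Let $c\in\Gamma$ be the involution fixing the point $p_*$ reached from $p_0$ along the segment from $1$ to $0$. All non-trivial elements of finite order are conjugate to $c$, and $ac$ is freely homotopic to the circle $x=-1$. For the cylinder, $a$ and $c$ generate $\Gamma$. For the torus there is a further generator $b$, covering a translation by $\pm2L$, with
\begin{equation}\label{rel}
bab^{-1}=ac .
\end{equation}
We write $A,B,C$ for the images of $a,b,c$. Since $c$ is $z\mapsto-z$,
\begin{equation}\label{C}
C=F(p_*)\di(-1,-1,1)F(p_*)^{-1}=2v\omega-I,
\end{equation}
where $v=F(p_*)e_3$ and $\omega=e_3^tF(p_*)^{-1}$. For $\lambda\in S^1$ we have $\omega=v^*$.

For an even solution, \eqref{alpha} gives
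\begin{equation}\label{refl}
S(\iota^*\alpha^\lambda)S=\alpha^{1/\lambda},\qquad \overline{\iota^*\alpha^\lambda}=\alpha^{-\bar\lambda}.
\end{equation}
Hence $(AC)(\lambda)$ is conjugate to $A(1/\lambda)$ and to $\overline{A(-\bar\lambda)}$. For imaginary $\lambda$, the action $\rho_\lambda$ on the space $\C^3$ of parallel sections extends to $\hat\Gamma$. An orientation reversing element acts by transport followed by complex conjugation, hence antilinearly.

\subsection{Dressing by subspaces}
Fix imaginary numbers $\lambda_1,\dots,\lambda_N$ with distinct absolute values in $(0,1)$. Let $W=(W_1,\dots,W_N)$ be a tuple of subspaces of $\C^3$. We write $\cO$ for the ring of holomorphic germs at the point under consideration.

\begin{lemma}\label{G}
There is a unique twisted rational loop $G_W$ which is unitary on $S^1$, positive definite at $0$, holomorphic and invertible on the closed unit disk away from the points $\epsilon^j\lambda_k$, and satisfies
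\begin{equation}\label{lattice}
G_W\cO^3=\{\xi\in\cO^3:\xi(\lambda_k)\in W_k\}\quad\text{at each }\lambda_k .
\end{equation}
It depends real analytically on $W$.
\end{lemma}

\begin{proof}
The module in \eqref{lattice} is $G_k\cO^3$ with $G_k=\Pi+(\lambda-\lambda_k)(I-\Pi)$, where $\Pi$ is the orthogonal projection onto $W_k$. At $q=\epsilon^j\lambda_k$ we prescribe the module $\sigma^j(G_k(\epsilon^{-j}\lambda))\cO^3$. It has the form $(\lambda-q)^{-n}\{\xi:\xi(q)\in Y\}$ with $n\in\{0,1\}$ and a subspace $Y$.

We treat the $6N$ points in turn. If $G$ is the product obtained so far, multiply it on the right by
\[
b_q^{-n}\big(\Pi'+b_q(I-\Pi')\big),\qquad b_q=\frac{\lambda-q}{1-\bar q\lambda},
\]
where $\Pi'$ is the orthogonal projection onto $G(q)^{-1}Y$. The result is unitary on $S^1$ and generates all the prescribed modules. Two such loops differ by a right factor which is holomorphic and invertible on the disk and unitary on $S^1$, hence constant. By polar decomposition exactly one of them is positive definite at $0$. Since $\sigma(G(\epsilon^{-1}\lambda))$ has the same properties, this loop is twisted.
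\end{proof}

Given a solution $u$ with extended frame $F$, put $W(p)=(F(p,\lambda_k)^{-1}W_k)_k$ and
\begin{equation}\label{dress}
F_W(p,\cdot)=G_W^{-1}F(p,\cdot)\,G_{W(p)},\qquad u_W(p)=u(p)-2\log\big(G_{W(p)}(0)\big)_{11}.
\end{equation}

\begin{proposition}\label{dressing}
The function $u_W$ defines a smooth solution on $\D$ with the same cubic differential as $u$, and $F_W$ is its extended frame. If $u$ is even, then $u_{\gamma W}\circ\gamma=u_W$ for all $\gamma\in\hat\Gamma$. If $\gamma\in\Gamma$ and $\gamma W=W$, then the monodromy of $F_W$ along $\gamma$ is $G_W^{-1}\rho(\gamma)G_W$.
\end{proposition}

\begin{proof}
By uniqueness, $G_{kW}=kG_Wk^{-1}$ for $k\in K$. So the construction is independent of the coordinate and applies at the branch points of $w$ as well. By \eqref{lattice}, $F_W$ is holomorphic and invertible at $\lambda_k$. Being twisted, it is so for all $0<|\lambda|\le1$. Its Maurer--Cartan form has a simple pole at $0$ with residue $G_{W(p)}(0)^{-1}\Phi\,G_{W(p)}(0)\,dw$, and Lemma \ref{normal} applies.

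For $\gamma\in\Gamma$ we have $(\gamma W)(\gamma p)=W(p)$, which gives both remaining claims for $\Gamma$. For orientation reversing $\gamma$ we have $(\gamma W)(\gamma p)=\overline{W(p)}$, and $G_{\overline W}(\lambda)=\overline{G_W(-\bar\lambda)}$ by uniqueness.
\end{proof}

\section{The monodromy of solutions with one cone point}\label{sec:mon}

\subsection{Two algebraic lemmas}

\begin{lemma}\label{alg}
Let $A\in SL(3,\C)$ and $C=2v\omega-I$ with $\omega v=1$. Assume that $A$ and $AC$ have the same eigenvalues $s_1,s_2,s_3$.
\begin{enumerate}
\item If $s_j+s_k\neq0$ for all $j,k$, then $A$ and $C$ generate an irreducible group.
\item If the $s_j$ are distinct and $\pi_j$ are the eigenprojections of $A$, then
\begin{equation}\label{kappa}
\kappa_j:=\omega\pi_jv=\prod_{k\ne j}\frac{s_j+s_k}{s_j-s_k}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
If $Y$ is a non-zero proper invariant subspace, then $C=-I$ on $Y$ or on $\C^3/Y$. There $AC=-A$, so two eigenvalues are opposite. For (2), let $t\to-s_j$ in
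\[
\prod_k(t-s_k)=\det(t+A-2Av\omega)=\prod_k(t+s_k)\cdot\Big(1-\sum_k\frac{2s_k\kappa_k}{t+s_k}\Big).\qedhere
\]
\end{proof}

For the monodromy of a solution and $\lambda\in S^1$, we have $\kappa_j=|\pi_jv|^2$.

For the torus, let $\Gamma'\subset\Gamma$ be the subgroup of index four which covers the translations in $2\Omega$. It is generated by $a^2$, $b^2$ and the conjugates of $c$.

\begin{lemma}\label{plane}
Let $\rho$ be a representation of the group $\Gamma$ of the torus in $SL(3,\C)$ with $C=2v\omega-I$. Assume that $A$ has distinct eigenvalues, $s_1=-s_2$, and $\omega\pi_1=\omega\pi_2=0$. Then the plane $\cV=\ker\omega$ is invariant, $C=-I$ and $AB=-BA$ on $\cV$, and the kernel of $\Gamma\to PGL(\cV)$ is $\Gamma'$.
\end{lemma}

\begin{proof}
The plane $\cV$ is the sum of the eigenlines of $A$ for $\pm s_1$. On it $AC=-A$, so it is also the sum of the eigenlines of $AC=BAB^{-1}$ for $\pm s_1$. Hence $B\cV=\cV$, and $BAB^{-1}=-A$ on $\cV$. Two anticommuting elements of $GL(2,\C)$ generate a Klein four-group in $PGL(2,\C)$.
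\end{proof}

\subsection{The choice of eigenvalues}
Fix $m\in(-\frac12,-\frac16)$ and put
\[
\beta=\frac1{16}+\frac{3m^2}4<\frac14,\qquad \psi=\frac{m(4m^2-1)}{32}>0,\qquad \theta=1-2\sqrt\beta>0 .
\]
Let $\nu_1,\nu_2,\nu_3$ be the roots of
\begin{equation}\label{cubic}
\nu^3-\beta\nu=\psi(\lambda^3+\lambda^{-3}),
\end{equation}
let $s_j=e^{2\pi i\nu_j}$, and let $\kappa_j$ be the product in \eqref{kappa}. For $\lambda^3=1$ the roots are
\[
\nu_1=-\tfrac m2+\tfrac14>\nu_2=-\tfrac m2-\tfrac14>\nu_3=m .
\]
We call $\lambda\in\C^*$ \emph{resonant} if $\lambda^6\ne1$ and two of the $s_j$ are opposite. Near such a point we label these two by $1$ and $2$.

\begin{lemma}\label{eig}
\begin{enumerate}
\item For $\lambda\in S^1$ the roots are real and distinct, and their differences are at most $2\sqrt\beta$. All $\kappa_j$ are positive for $\lambda^6\neq1$. For $\lambda^6=1$ exactly two of them vanish, each to second order. At $\lambda=1$ these are $\kappa_1,\kappa_2$.
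\item At a resonant point, $s_1+s_2$ has a simple zero and $s_3\ne\pm s_1$. Hence $\kappa_1,\kappa_2$ have simple zeros and $\kappa_3\ne0$.
\item There is a sequence of imaginary resonant points tending to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\{j,k,l\}=\{1,2,3\}$ we have
\begin{equation}\label{diff}
(\nu_j-\nu_k)^2=4\beta-3\nu_l^2=\tfrac14+3(m^2-\nu_l^2).
\end{equation}
On $S^1$ the right side of \eqref{cubic} varies in $[-2\psi,2\psi]$, so the roots are real and distinct, say $\nu_1>\nu_2>\nu_3$. As functions of this right side, $\nu_1,\nu_3$ have positive derivative and $\nu_2$ has negative derivative. Therefore $\nu_3\le m$, $\nu_1\ge-m$ and $|\nu_2|\le\frac m2+\frac14<|m|$. By \eqref{diff},
\[
\nu_1-\nu_2\le\tfrac12,\qquad \nu_2-\nu_3\le\tfrac12,\qquad \tfrac12<\nu_1-\nu_3\le2\sqrt\beta<1 .
\]
Equality holds in the first inequality only for $\lambda^3=1$ and in the second only for $\lambda^3=-1$, with contact of order exactly two. Now (1) follows from $\kappa_j=-\cot\pi(\nu_j-\nu_k)\cot\pi(\nu_j-\nu_l)$.

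If $s_1=-s_2$, then $\nu_1-\nu_2=\pm(n+\frac12)$ with an integer $n\ge0$. For $n=0$, \eqref{diff} gives $\nu_3=\pm m$ and hence $\lambda^6=1$. For $n\ge1$ it shows that $\nu_3$ is imaginary and non-zero. Then $\nu_1-\nu_3$ is not real, so $s_3\ne\pm s_1$. Moreover $d\nu_3/d\lambda\ne0$ by \eqref{cubic}, and so $d(\nu_1-\nu_2)/d\lambda\neq0$ by \eqref{diff}. This proves (2). The corresponding values of $\nu_3^3-\beta\nu_3$ are imaginary and tend to infinity with $n$, which gives (3).
\end{proof}

\section{Solutions on the cylinder with equivariant ends}\label{sec:cyl}

\subsection{Translationally equivariant solutions}
For any $u$ we have $\alpha(\partial_y)=iD$, where $D=\lambda^{-1}\Phi+\lambda\Phi^*+\frac12u_xH$. One computes
\begin{equation}\label{D}
\begin{gathered}
\det(\nu-D)=\nu^3-\mathcal E\nu-\psi(\lambda^3+\lambda^{-3}),\\
\mathcal E=\tfrac14u_x^2+2e^u+\psi^2e^{-2u}.
\end{gathered}
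\end{equation}
For $u=U(x)$, equation \eqref{GC} reads $U''=4\psi^2e^{-2U}-4e^U$, and $\mathcal E$ is a first integral. By $U$ we always mean a solution with $\mathcal E=\beta$. It is periodic. It is not constant, since \eqref{cubic} has three distinct real roots at $\lambda=1$ and hence $\beta>3\psi^{2/3}=\min\mathcal E$.

\begin{definition}
A \emph{model solution} is an even solution $u$ on the cylinder such that, for some $U$, the function $u-U$ and all its derivatives are $O(e^{-\theta x})$ as $x\to+\infty$.
\end{definition}

For a model solution and fixed $\lambda$, the holonomy along the circle through a point with $x>1$ is
\begin{equation}\label{hol}
F^{-1}AF=\exp(2\pi iD_U(x))+O(e^{-\theta x}),
\end{equation}
where $D_U$ is the matrix $D$ of $U$. So $A$ has the eigenvalues $s_j$ of Section \ref{sec:mon}. By \eqref{refl}, so does $AC$.

\begin{lemma}\label{simple}
For a model solution and $\lambda^6\ne1$, only scalars commute with both $A$ and $C$. At $\lambda=1$ the vectors $\pi_1v,\pi_2v$ have simple zeros, and $\pi_3v\ne0$.
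\end{lemma}

\begin{proof}
If $\lambda$ is not resonant, use Lemma \ref{alg}(1). At a resonant point each $\kappa_j$ vanishes at most to first order, so $\pi_jv\ne0$ or $\omega\pi_j\ne0$. A matrix commuting with $A$ has the form $Y=\sum y_j\pi_j$. If it commutes with $v\omega$, then $Yv=y_0v$ and $\omega Y=y_0\omega$ for some $y_0$, and all $y_j$ equal $y_0$. The last claim follows from Lemma \ref{eig}(1) and $\kappa_j=|\pi_jv|^2$.
\end{proof}

\subsection{The potential and its parallel metric}
Put $\mu=\lambda^3$ and
\[
n=\tfrac m2(3\mu-\mu^3),\qquad p_1=\tfrac38(m^2-n^2),\qquad p_2=\psi(\mu+\mu^{-1})-\tfrac14n^3+\tfrac1{16}n-np_1 .
\]
The Laurent polynomials $p_1$ and $p_2$ are even and odd, respectively. Both vanish together with their derivatives at $\mu=\pm1$. Hence
\[
M=\frac{1-\mu^2}{\lambda}(E_{13}+E_{32})+\frac{\lambda^2p_2}{(1-\mu^2)^2}E_{21}+\frac{\lambda p_1}{1-\mu^2}(E_{23}+E_{31})-\frac n2\di(1,1,-2)
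\]
is a twisted Laurent polynomial in $\lambda$. It is odd and has real coefficients. We consider the potential
\[
\eta=\big(M-\tfrac14\coth(w/2)H\big)dw .
\]
It has a simple pole at $\lambda=0$ with residue \eqref{res}, where $a_0=1$ and $b_0=\psi$. It also satisfies $\overline{\iota^*\eta^\lambda}=\eta^{-\bar\lambda}$.

Since $M_{12}=0$, the gauge $\di(z,z^{-1},1)$, $z^2=w$, turns $\eta$ into a potential which is holomorphic at $z=0$ and has $a_0=2$ with respect to $dz$. So the monodromy of $\eta$ around $0$ has the form $C=2v\omega-I$, with $v,\omega$ holomorphic in $\lambda$.

The ends $x\to\pm\infty$ are regular singular points, with limits $M_\pm=M\mp\frac14H$. For both signs
\begin{align*}
\det(\nu-M_\pm)&=\big((\nu+\tfrac n2)^2-\tfrac1{16}\big)(\nu-n)-2p_1(\nu+\tfrac n2)-p_2\\
&=\nu^3-\beta\nu-\psi(\mu+\mu^{-1}).
\end{align*}
Thus Lemmas \ref{alg} and \ref{eig} apply to the monodromy $A,C$ of $\eta$. For $\lambda\in S^1$ with $\lambda^6\ne1$, the form
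\begin{equation}\label{form}
\langle\xi,\xi\rangle=\sum_j\kappa_j\frac{|\pi_j\xi|^2}{|\pi_jv|^2}
\end{equation}
is positive definite and $A$-invariant. It is $C$-invariant because $\langle\xi,v\rangle=\omega\xi$.

For $\lambda^6=1$ the potential is block diagonal with respect to $\C^2\oplus\C$. So $v$ and $\omega$ are eigenvectors of $A$ there, and both $\pi_jv$ and $\omega\pi_j$ vanish for the two indices with $\kappa_j=0$. These zeros are simple, since the zero of $\kappa_j$ is double. Therefore \eqref{form} extends to a real analytic positive definite form on all of $S^1$.

After normalizing the determinant we obtain a single-valued parallel metric $h$ for $\eta$. It is unique by Lemma \ref{alg}(1). Hence it is twisted and satisfies $h(w,\lambda)=\overline{h(-\bar w,-\bar\lambda)}$. By \eqref{iwa} it defines an even solution $u$. This solution is smooth at the cone point, as one sees by applying \eqref{iwa} to the gauged potential in the coordinate $z$.

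\begin{lemma}
The solution $u$ is a model solution.
\end{lemma}

\begin{proof}
For $\lambda\in S^1$ the eigenvalues of $M_+$ differ by less than $1$. So on $x>0$ the Frobenius method gives a twisted solution $\Psi=e^{wM_+}R$ of $d\Psi=\Psi\eta$, where $R$ is $2\pi i$-periodic and $R=I+O(e^{-x})$ uniformly on $S^1$. Write $h=\Psi^*h_0\Psi$. The form $h_0$ is invariant under $e^{2\pi iM_+}$, which has distinct eigenvalues. Hence $M_+$ is self-adjoint for $h_0$, and
\[
h=R^*h^\infty R,\qquad h^\infty=h_0e^{2xM_+}.
\]
Here $h^\infty$ is a twisted parallel metric for $M_+dw$. Its factor $V_\infty(x)$ in \eqref{iwa} defines a solution $U(x)$ with $D_U=V_\infty M_+V_\infty^{-1}$. In particular $\mathcal E=\beta$.

On $S^1$ we have $\|V_\infty\|\,\|V_\infty^{-1}\|=O(e^{2\sqrt\beta x})$, so $T=V_\infty RV_\infty^{-1}=I+O(e^{-\theta x})$. The loop $Q=V_+V_\infty^{-1}$ satisfies $Q^*Q=T^*T$ on $S^1$. The maximum principle gives $\|Q(0)^{\pm1}\|\le1+O(e^{-\theta x})$ in the operator norm. Since $Q(0)=\exp(\frac12(u-U)H)$, we obtain $u-U=O(e^{-\theta x})$. Interior elliptic estimates give the same bound for the derivatives.
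\end{proof}

\subsection{Creating invariant planes}
Fix imaginary resonant points $\lambda_1,\dots,\lambda_N$ with distinct absolute values in $(0,1)$.

\begin{theorem}\label{model}
There is a model solution with $\pi_jv\neq0$ at $\lambda_k$ for all $j$ and $k$.
\end{theorem}

\begin{proof}
Start from any model solution $u$, and let $W_k$ be the span of the vectors $\pi_jv$ at $\lambda_k$. By \eqref{C} this is the smallest $\Gamma$-invariant subspace containing $v$. So it is spanned by the fixed vectors of the involutions in $\Gamma$, and it is invariant under $\hat\Gamma$. By Proposition \ref{dressing}, $u_W$ is an even solution on the cylinder.

Each $\pi_jv$ vanishes at $\lambda_k$ at most to first order. Hence the three germs $\pi_jv$ are a basis of the module \eqref{lattice}, and the germs $G_W^{-1}\pi_jv$ are a basis of $\cO^3$. They are the components of the fixed vector $G_W^{-1}v$ of $G_W^{-1}CG_W$ in the eigenlines of $G_W^{-1}AG_W$. This is the required non-vanishing.

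The subspace $W_k(p)$ is a sum of eigenlines of the holonomy \eqref{hol} at $\lambda_k$, whose eigenvalues are distinct. So it is $O(e^{-\theta x})$-close to the corresponding sum of eigenlines of $D_U(x)$. The latter is parallel for $U$ and independent of $y$. Dressing $U$ by these subspaces gives a solution $\tilde U(x)$ with $D_{\tilde U}$ conjugate to $D_U$, hence with $\mathcal E=\beta$. The correction term in \eqref{dress} is a smooth function on a product of Grassmannians. Therefore $u_W-\tilde U=O(e^{-\theta x})$, and the derivatives follow by elliptic estimates.
\end{proof}

\section{Non-degeneracy of the model solutions}\label{sec:nondeg}

Let $u$ be a model solution, and fix $0<\delta<\theta/2$. With $\Delta=\partial_x^2+\partial_y^2$ put
\[
J_u=\Delta+q_u,\qquad q_u=4e^u+8\psi^2e^{-2u}.
\]
A \emph{Jacobi field} is a pair $(\dot u,\dot\psi)$ consisting of an even smooth function on the orbifold and a real number, such that
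\[
J_u\dot u=8\psi\dot\psi e^{-2u},\qquad |\dot u|+|\nabla\dot u|=O(e^{\delta|x|}).
\]

We need two functionals. Consider pairs $(u+\varphi,\tilde\psi)$ near $(u,\psi)$, not necessarily solutions, with $\varphi$ in the Sobolev space $H^2(\{|x|<2\})$. Define $A(\lambda)$ and $v(\lambda)$ by integrating \eqref{alpha} along the circle and the segment of Section \ref{sub:cone}. By the trace theorem they depend smoothly on $(\varphi,\tilde\psi)$. For $j=1,2$, the section $\pi_jv$ of the $j$-th eigenline has a unique zero $\zeta_j$ near $\lambda=1$, by Lemma \ref{simple}. Put
\[
I_1=\log|\zeta_1|,\qquad I_2=\arg\big(e^{-2\pi im}s_3(1)\big).
\]
These smooth functionals vanish at $(u,\psi)$. A dot will denote the derivative in the direction $(\dot u,\dot\psi)$.

\begin{theorem}\label{nondeg}
A Jacobi field with $\dot I_1=\dot I_2=0$ is zero.
\end{theorem}

For the proof we need an estimate at $\lambda=0$. Let $\nabla=\nabla'+\nabla''$ be the $\lambda$-independent part of $d+\alpha$, split by type. Let $\|\cdot\|$ be the $L^2$-norm on the cylinder, for the metric $e^u|dw|^2$, of a section multiplied by $e^{-|x|/2}$.

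\begin{lemma}\label{coercive}
There is a constant $c_0$ such that every trace-free endomorphism field $X$ on the cylinder with $\|X\|+\|\nabla X\|<\infty$ satisfies
\[
\|X\|+\|\nabla X\|\le c_0\big(\|\nabla''X\|+\|[\Phi\,dw,X]\|\big).
\]
\end{lemma}

\begin{proof}
On the ends, the bounded gauge $e^{uH/2}$ turns $\nabla''$ into $\bar\partial$. The weighted operator $2\partial_{\bar w}$ has the Fourier symbol $i\xi-k\pm\frac12$, $(\xi,k)\in\R\times\Z$, which has no zeros. Together with interior estimates, this bounds the left side by a multiple of $\|\nabla''X\|+\|X\|_{L^2(|x|<3)}$. By Rellich's theorem it suffices to show that $\nabla''X=0$ and $[\Phi,X]=0$ imply $X=0$.

Since $\Phi^3=\psi I$ and $\nabla''\Phi=0$, we have $X=f_1\Phi+f_2\Phi^2$ with $f_1,f_2$ holomorphic away from the cone point. Now $X_{13}=f_1e^{u/2}$ and $X_{12}=f_2e^u$. Near the cone point $X$ is bounded and $e^u\to\infty$. So $f_1,f_2$ extend holomorphically and vanish at $0$. They are constant because $\|X\|<\infty$, and hence zero.
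\end{proof}

\begin{proof}[Proof of Theorem \ref{nondeg}]
The family $\alpha+t\dot\alpha$ is flat modulo $t^2$. So \eqref{C}, \eqref{refl} and Lemma \ref{alg}(2) can be used modulo $t^2$.

\medskip
{\bf Step 1:} \emph{The eigenvalues do not vary.} At $\lambda=1$ the matrices $A$ and $AC$ remain conjugate by \eqref{refl}, so \eqref{kappa} remains valid. Since $\kappa_1=|\pi_1v|^2$ and $\pi_1v=0$ there, we get $\dot\kappa_1=0$, that is, $\dot\nu_1=\dot\nu_2$. As $\dot I_2=0$ and $\sum\dot\nu_j=0$, all $\dot\nu_j$ vanish at $\lambda=1$.

For $\lambda\in S^1$ and every circle $x=\mathrm{const}>0$ we have
\[
2\pi i\dot\nu_j=\oint\tr(\Pi_j\dot\alpha),\qquad \Pi_j=F^{-1}\pi_jF .
\]
By \eqref{hol}, $\Pi_j$ differs from the eigenprojection of $D_U$ by $O(e^{-\theta x})$. So, up to $O(e^{(\delta-\theta)x})$, the number $\dot\nu_j$ is the mean over $y$ of the first variation of the eigenvalue of $D$. Let $\dot\beta(x)$ be the mean of $\dot{\mathcal E}$. Then \eqref{D} gives
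\[
(3\nu_j^2-\beta)\dot\nu_j=\nu_j\dot\beta(x)+\dot\psi(\lambda^3+\lambda^{-3})+o(1),\qquad x\to\infty .
\]
Taking $\lambda=1$, we find $\dot\psi=0$ and $\dot\beta(x)\to0$. Hence $\dot\nu_j=0$ on $S^1$. By analyticity the characteristic polynomial of $A$ is stationary for all $\lambda$. By \eqref{refl} the same holds for $AC$. In particular $\dot\kappa_j=0$.

\medskip
{\bf Step 2:} \emph{The variation is a gauge transformation for all $\lambda\in\C^*$.} Outside a discrete set of $\lambda$, the $s_j$ are distinct and $T=(\pi_1v,\pi_2v,\pi_3v)$ is invertible. The matrices $T^{-1}AT$ and $T^{-1}CT$ depend only on the $s_j$, by \eqref{kappa}. So the trace-free part $Y$ of $\dot TT^{-1}$ satisfies
\[
\dot A=[Y,A],\qquad \dot C=[Y,C].
\]
For $\lambda^6\ne1$ the map $Y\mapsto([Y,A],[Y,C])$ is injective on $\mathfrak{sl}(3,\C)$, by Lemma \ref{simple}. Using local holomorphic left inverses, we see that $Y$ extends holomorphically to all these $\lambda$. The field $X=F^{-1}\dot F-F^{-1}YF$ is $\Gamma$-invariant. It is the unique trace-free solution on the cylinder of
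\begin{equation}\label{X}
dX+[\alpha,X]=\dot\alpha .
\end{equation}
By uniqueness $X$ is twisted, is skew-Hermitian for $\lambda\in S^1$, and satisfies
\begin{equation}\label{Xrefl}
X(-\bar w,\lambda)=SX(w,1/\lambda)S .
\end{equation}

Near $\lambda=1$, the function $\dot TT^{-1}+(\dot\zeta_1\pi_1+\dot\zeta_2\pi_2)/(\lambda-1)$ is holomorphic. On $S^1$ near $1$, $\kappa_1$ is $|\lambda-\zeta_1|^2$ times a positive function. So $\dot\kappa_1=0$ gives $\operatorname{Im}\dot\zeta_1=0$, while $\operatorname{Re}\dot\zeta_1=\dot I_1=0$. Thus $X$ has at most a simple pole at $1$, and its residue is everywhere conjugate to $\dot\zeta_2(\pi_2-\frac13I)$. By \eqref{Xrefl} this matrix is conjugate to its negative, so $\dot\zeta_2=0$. Hence $X$ is holomorphic at $1$. Being twisted, it is holomorphic on $\C^*$.

\medskip
{\bf Step 3:} \emph{The gauge transformation extends to $\lambda=0$.} Fix $\lambda$ for which the $s_j$ are distinct. On $x>1$ the holonomy $\mathcal A=F^{-1}AF$ and its eigenprojections $\Pi_j$ are bounded. Integrating \eqref{X} around a circle gives $\mathcal AX\mathcal A^{-1}-X=O(e^{\delta x})$, which bounds $\Pi_jX\Pi_k$ for $j\ne k$. Moreover $d\tr(\Pi_jX)=\tr(\Pi_j\dot\alpha)=O(e^{\delta x})$. The other end is treated in the same way. So $X$ and $\nabla X$ are $O(e^{\delta|x|})$, and Lemma \ref{coercive} applies. By \eqref{X},
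\[
\nabla''X=\dot\alpha''+\lambda[\Phi^*d\bar w,X],\qquad [\Phi\,dw,X]=\lambda\dot\alpha'-\lambda\nabla'X .
\]
The norms of $\dot\alpha''$ and $\lambda\dot\alpha'$ are bounded as $\lambda\to0$, and for small $\lambda$ the other two terms can be absorbed. So $\|X\|$ is bounded on a dense set of $\lambda$ near $0$. Pairing with compactly supported test fields shows that the negative Laurent coefficients of $X$ vanish.

\medskip
{\bf Step 4:} Since $X$ is skew-Hermitian on $S^1$, it is now independent of $\lambda$. As it is twisted, $X=i\tau H$ with a real function $\tau$. The $\lambda^{-1}$-term of \eqref{X} is $[\Phi,X]=\dot\Phi$. Its $(1,3)$-entry reads $-i\tau=\dot u/2$. Since $\dot u$ is real, $\dot u=0$.
\end{proof}

\section{Solutions on long tori}\label{sec:tori}

In this section $u$ is the model solution of Theorem \ref{model}, and $U$ is its limit. We let $L$ run through the large critical points of $U$. Then $U$ is symmetric about $L$, and $|U''(L)|$ is bounded away from zero. We write $\|\varphi\|_{k,\delta}$ for the $H^k$-norm on $\{|x|<L\}$ in which $\varphi$ and its derivatives are multiplied by $e^{-\delta|x|}$. Implied constants are independent of $L$.

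\subsection{The linear estimate}
Let $\Theta:\R\to[0,1]$ be smooth, increasing from $0$ to $1$, with $\Theta'$ supported in $(-1,0)$. The function
\[
u_L=u+\Theta(|x|-L+1)\big(U(|x|)-u\big),\qquad |x|\le L,
\]
defines a smooth even metric on the torus of length $2L$.

\begin{lemma}\label{linear}
For large $L$, let $\dot\psi\in\R$ and let $\varphi\in H^2(\{|x|<L\})$ be even, with $\varphi_x(L,y)$ independent of $y$. Then
\[
\|\varphi\|_{2,\delta}+|\dot\psi|\lesssim\big\|e^{-u_L}(J_{u_L}\varphi-8\psi\dot\psi e^{-2u_L})\big\|_{0,\delta}+\sum_{j=1,2}|dI_j(\varphi,\dot\psi)| .
\]
\end{lemma}

\begin{proof}
Suppose first that $\varphi$ vanishes for $|x|\le R$, where $R\ge1$, and work on $x>0$. We claim that
\begin{equation}\label{end}
\|\varphi\|_{2,\delta}\lesssim\|J_U\varphi\|_{0,\delta}
\end{equation}
uniformly in $R$. The operator $J_U$ respects the splitting of $\varphi$ into its mean over $y$ and the remainder. Direct computation gives
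\[
J_UU'=0,\qquad J_Ue^{-U}=4\beta e^{-U}.
\]
By the first identity, the Hill equation $\varphi''+q_U\varphi=0$ has a periodic solution, so its solutions grow at most linearly. Variation of constants from $x=R$ and Young's inequality give \eqref{end} for the mean.

The remainder, again called $\varphi$, satisfies the Neumann condition at $L$. Put $\xi=e^{-\delta x}\varphi$. The function $e^{-U}$ is positive and has zero derivative at $L$. So the second identity yields $\int(\xi_x^2-q_U\xi^2)\ge-4\beta\int\xi^2$. Also $\int\xi_y^2\ge\int\xi^2$. Therefore
\[
-\int e^{-2\delta x}\varphi J_U\varphi=\int\big(|\nabla\xi|^2-q_U\xi^2-\delta^2\xi^2\big)\ge(1-4\beta-\delta^2)\int\xi^2 .
\]
Since $\delta^2<\theta<1-4\beta$, elliptic estimates for the Neumann problem complete the proof of \eqref{end}.

Fix $R$ so large that \eqref{end} also holds with $J_{u_L}$ in place of $J_U$. A cut-off and interior estimates then give the inequality of the lemma with the additional term $\|\varphi\|_{L^2(|x|<R+2)}+|\dot\psi|$ on the right. If the lemma were false, there would be a sequence with $L\to\infty$, left side equal to $1$ and right side tending to $0$. A subsequence converges weakly in $H^2_{loc}$, and the limit is non-zero because of the additional term. By interior estimates the limit is a Jacobi field, and it has $\dot I_1=\dot I_2=0$. This contradicts Theorem \ref{nondeg}.
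\end{proof}

\subsection{Closing the cylinder}

\begin{proposition}\label{glue}
For large $L$ there is an even solution $(\tilde u,\tilde\psi)$ with $I_1=I_2=0$ on a torus of length $2(L+t)$. As $L\to\infty$ we have $t\to0$, $\tilde\psi\to\psi$ and $\tilde u-u\to0$ in $H^2(\{|x|<2\})$.
\end{proposition}

\begin{proof}
We vary the length by the substitution $x\mapsto x+t\Theta(x-L)$ on $x>0$, and symmetrically on $x<0$. This turns $\Delta$ into
\[
\Delta_t=\Big(\frac{1}{1+t\Theta'(|x|-L)}\partial_x\Big)^2+\partial_y^2 .
\]
With $\tilde u=u_L+\varphi$ consider the map
\[
\mathcal F(\varphi,\tilde\psi,t)=\Big(e^{-u_L}\big(\Delta_t\tilde u+4e^{\tilde u}-4\tilde\psi^2e^{-2\tilde u}\big),\,I_1,\,I_2\Big)
\]
from a neighbourhood of $(0,\psi,0)$ in $H^2\times\R^2$ to $L^2\times\R^2$. The spaces consist of even functions on the orbifold torus of length $2L$ with the metric $e^{u_L}|dw|^2$. Near the cone point $u_L=u$ is a solution, so the coefficients are smooth in $z$. The map $\mathcal F$ is smooth, its second derivative is $O(L)$ on a ball of fixed radius, and $\mathcal F(0,\psi,0)=O(e^{-\theta L})$.

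Its differential at $(0,\psi,0)$ is Fredholm of index zero. On $x>0$, with $\Theta=\Theta(x-L)$, we have
\[
\partial_t\Delta_tU|_{t=0}=-2\Theta'U''-\Theta''U'=-J_U(\Theta U').
\]
So the first component of $d\mathcal F(\dot\varphi,\dot\psi,\dot t)$ is the expression in Lemma \ref{linear} for $\varphi=\dot\varphi-\dot t\,\Theta U'$. This function satisfies $\varphi_x(L,y)=-\dot t\,U''(L)$. Lemma \ref{linear} and the trace theorem show that the differential is injective, hence invertible, with inverse of norm $O(e^{\delta L})$.

Since $Le^{(2\delta-\theta)L}\to0$, the contraction principle gives a zero of $\mathcal F$ at distance $O(e^{(\delta-\theta)L})$ from $(0,\psi,0)$. It is smooth by elliptic regularity.
\end{proof}

\subsection{The monodromy of the glued solutions}

\begin{theorem}\label{torus}
For every $m\in(-\frac12,-\frac16)$ and $N\ge1$ there is an even solution on a torus with the following properties.
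\begin{enumerate}
\item At $N$ imaginary points $\lambda_1,\dots,\lambda_N$ with distinct absolute values in $(0,1)$, there are $\hat\Gamma$-invariant planes $\cV_k$ for which $\Gamma\to PGL(\cV_k)$ has kernel $\Gamma'$.
\item For $\lambda$ in a non-empty open set, only scalars commute with $\rho_\lambda(\Gamma')$.
\item The representation $\rho_1$ preserves an orthogonal splitting $\cV\oplus\C v$, the kernel of $\Gamma\to PGL(\cV)$ is $\Gamma'$, and
\[
\rho_1(\Gamma')=\{\di(t,t,t^{-2}):t\in\mathcal T\},\qquad \mathcal T=\langle-1,e^{2\pi im}\rangle\subset S^1 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Take the solution of Proposition \ref{glue} with $L$ large. Its matrices $A,C$ and its vector $v$ are close to those of the model, locally uniformly in $\lambda$. Because of \eqref{rel}, formula \eqref{kappa} holds exactly.

By Lemma \ref{eig}(2), $s_1+s_2$ has a unique zero near each of the chosen resonant points, and this zero is simple. We call it $\lambda_k$ again. It is imaginary, since $A(\lambda)$ is conjugate to $\overline{A(-\bar\lambda)}$. At $\lambda_k$ we have $\kappa_1=\kappa_2=0$. On the other hand $\pi_1v$ and $\pi_2v$ are still non-zero, by Theorem \ref{model}. Hence $\omega\pi_1=\omega\pi_2=0$, and Lemma \ref{plane} gives the plane $\cV_k$. It is the $(-1)$-eigenspace of every involution in $\Gamma$, so it is $\hat\Gamma$-invariant. This proves (1).

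In a punctured neighbourhood of $\lambda_1$ the matrix $A^2$ has distinct eigenvalues and all $\kappa_j$ are non-zero. So only scalars commute with $A^2$ and $C$, which is (2).

Since $I_1=0$, the point $\zeta_1$ lies on $S^1$. It is the only zero of $\kappa_1=|\pi_1v|^2$ on $S^1$ near $1$. By \eqref{rel} and \eqref{refl} we have $\kappa_1(\lambda)=\kappa_1(1/\lambda)$, so $\zeta_1=1$. As $s_1+s_3\ne0$ there, \eqref{kappa} gives $s_1=-s_2$ and $\kappa_2=0$. Hence $\pi_1v=\pi_2v=0$ at $\lambda=1$. By unitarity Lemma \ref{plane} applies, and $\C v=\cV^\perp$ is invariant as well.

Let $\chi$ be the character of $\Gamma$ on $\C v$. It factors through $\Omega$, and $\chi(a)=e^{2\pi im}$ because $I_2=0$. Let $\hat\iota\in\hat\Gamma$ be a lift of $\iota$. By \eqref{refl} there is a constant matrix $R$ with $F(\hat\iota p,1)=RF(p,1)S$. So $\rho_1(\hat\iota\gamma\hat\iota^{-1})=R\rho_1(\gamma)R^{-1}$. All involutions of $\Gamma$ have the image $C$, so $R$ commutes with $C$ and preserves $\C v$. Therefore $\chi(b)=\chi(\hat\iota b\hat\iota^{-1})=\chi(b)^{-1}$.

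On $\cV$ the matrices $A$ and $B$ anticommute and hence are trace-free. It follows that on $\cV$
\[
A^2=-e^{-2\pi im}I,\qquad B^2=-\chi(b)^{-1}I=\pm I,\qquad C=-I .
\]
This proves (3).
\end{proof}

\section{Families of compact minimal Lagrangian surfaces}\label{sec:fam}

\subsection{Proof of Theorem \ref{main}}
Write $g=2k+1$ and apply Theorem \ref{torus} with
\[
m=-\frac{k+1}{6k}.
\]
Let $\Gamma_1$ be the kernel of $\rho_1:\Gamma\to PSU(3)$. It is contained in $\Gamma'$, and
\[
\Gamma'/\Gamma_1\cong\{t^3:t\in\mathcal T\}=\langle-1,e^{6\pi im}\rangle
\]
has order $2k$. So $\Gamma_1$ has index $8k$ in $\Gamma$. It is torsion free, because $C$ is not scalar. The torus has orbifold Euler characteristic $-\frac12$. Hence $\Sigma=\D/\Gamma_1$ is a compact Riemann surface of Euler characteristic $-4k$, that is, of genus $g$.

The parameter space is
\[
\mathcal P=\mathbb P(\cV_1)\times\dots\times\mathbb P(\cV_N)\cong(\C P^1)^N .
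\]
For $\ell\in\mathcal P$ let $u_\ell$ and $F_\ell$ be given by \eqref{dress}, and put $\f_\ell=F_\ell(\cdot,1)e_3$ and $f_\ell=[\f_\ell]$.

\medskip
{\bf Step 1:} \emph{The surfaces close up.} Every $\ell$ is fixed by $\Gamma'$. By Proposition \ref{dressing}, the monodromy of $F_\ell$ on $\Gamma'$ is $G_\ell^{-1}\rho\,G_\ell$. At $\lambda=1$ it is scalar on $\Gamma_1$. So $f_\ell$ is a conformal minimal Lagrangian immersion of $\Sigma$, which depends real analytically on $\ell$. Its cubic differential is independent of $\ell$, and so is its area, by minimality. This proves (1).

\medskip
{\bf Step 2:} \emph{The metrics are different.} If $u_\ell=u_{\ell'}$, then $F_\ell=F_{\ell'}$. So $G_{\ell'}G_\ell^{-1}$ commutes with $\rho(\Gamma')$. By Theorem \ref{torus}(2) it is a scalar rational function. At each $\lambda_j$ both $\det G_\ell$ and $\det G_{\ell'}$ vanish to order exactly two, so this function is finite and non-zero there. By \eqref{lattice} the images of $G_\ell(\lambda_j)$ and $G_{\ell'}(\lambda_j)$ are $\ell_j$ and $\ell_j'$. Hence $\ell=\ell'$.

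Let $ds^2_\ell$ be the induced metric. If $f_\ell$ and $f_{\ell'}$ are congruent, then $ds^2_{\ell'}=\phi^*ds^2_\ell$, where $\phi$ belongs to the finite group of conformal and anticonformal automorphisms of $\Sigma$. This proves (2).

\medskip
{\bf Step 3:} \emph{The generic member is not a multiple cover.} The finite group $\hat\Gamma/\Gamma'$ acts faithfully on $\mathcal P$. Indeed, $\Gamma/\Gamma'$ does so by Theorem \ref{torus}(1), and the other elements act antiholomorphically. So the stabilizer of $\ell$ in $\hat\Gamma$ is $\Gamma'$ for all $\ell$ in a dense open set $\mathcal P_0$.

Let $\ell\in\mathcal P_0$, and let $\gamma$ be a diffeomorphism of $\D$ with $f_\ell\circ\gamma=f_\ell$. Then $\gamma$ is an isometry, and $\f_\ell\circ\gamma$ is a constant multiple of $\f_\ell$. By \eqref{hopf}, $\gamma^*dw$ equals $\tau\,dw$ or $-\tau\,d\bar w$ with $\tau^3=1$. So $\gamma$ covers a Euclidean motion, which preserves the set $\Omega$ of branch values. As $\Omega$ is rectangular, $\tau=1$ and $\gamma\in\hat\Gamma$.

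Proposition \ref{dressing} and Step 2 now give $\gamma\ell=\ell$, so $\gamma\in\Gamma'$. The monodromy of $f_\ell$ along $\gamma$ fixes a Lagrangian surface pointwise, hence is trivial in $PSU(3)$. Thus $\gamma\in\Gamma_1$, and $f_\ell$ does not factor through a non-trivial covering.

\medskip
{\bf Step 4:} For $\phi$ as in Step 2, let $Z_\phi$ be the closed set of $\ell$ with $\phi^*ds^2_\ell=ds^2_\ell$. Choose $\ell_0\in\mathcal P_0$ outside the boundaries of these finitely many sets. Suppose that $\ell,\ell'$ lie in a sufficiently small neighbourhood of $\ell_0$ and that $ds^2_{\ell'}=\phi^*ds^2_\ell$. By continuity $\ell_0\in Z_\phi$, so $Z_\phi$ contains this neighbourhood. Then $ds^2_{\ell'}=ds^2_\ell$ and $\ell'=\ell$. This proves (3). \qed

\subsection{Proof of Theorem \ref{cones}}
Write $g=2k+1$ with $k\ge2$, and take
\[
m=-\frac{k-1}{2k}\in\Big(-\frac12,-\frac16\Big).
\]
Now let $\Gamma_1$ be the kernel of $\rho_1:\Gamma\to SU(3)$. The group $\mathcal T$ has order $2k$, so $\Sigma=\D/\Gamma_1$ again has genus $g$. The minimal Legendrian immersions $\f_\ell$ descend to $\Sigma$. Since $\det F_\ell=1$, their cones all have the same constant Lagrangian angle. After multiplication by a fixed unit complex number they are special Lagrangian.

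Steps 1--4 apply to the $\f_\ell$ without change. In Step 3 the monodromy now fixes $\f_\ell$ itself, so it is trivial in $SU(3)$. Finally, a real analytic immersion of a closed connected surface is a covering of the surface formed by the germs of its local images. So for $\ell\in\mathcal P_0$ the cone determines $\f_\ell$ up to reparametrization. Hence the cones obtained in Step 4 are pairwise non-congruent as subsets of $\C^3$. \qed

\begin{example}
For $g=3$ we have $m=-\frac13$, $\beta=\frac7{48}$ and $\psi=\frac5{864}$. At $\lambda=1$ the roots of \eqref{cubic} are $\frac5{12},-\frac1{12},-\frac13$. The surface $\Sigma$ is a Galois cover of a long rectangular torus, with a non-abelian group of order eight. Its cubic differential is the cube of a holomorphic one-form with four simple zeros. As $N$ grows, only the length of the torus and the choice of model solution have to change.
\end{example}

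\begin{remark}
\begin{enumerate}
\item By Theorem \ref{main}, the conformal structure, the cubic differential and the conjugacy classes of the monodromy for all $\lambda\in S^1$ do not determine a compact minimal Lagrangian surface of higher genus, even up to countably many choices.
\item The surfaces are immersed. In $\C P^2$ this is unavoidable, since a compact orientable embedded Lagrangian surface there is a torus. In $S^5$ we make no claim of embeddedness. Whether there are non-trivial families of higher genus with embedded links, or families of even genus, is not decided here.
\end{enumerate}
\end{remark}

\end{document}
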